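\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbf Z}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\T}{{\mathbf T}}
\newcommand{\TT}{{\mathbf T^2}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\Prob}{{\mathbf P}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\Act}{{\mathcal S}}
\newcommand{\w}{{\mathbf w}}
\newcommand{\Op}{\operatorname{Op}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Gaussian value distribution for perturbed cat maps]
{Gaussian value distribution for eigenfunctions of perturbed cat maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Berry's random wave conjecture for almost every member of a
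family of smooth Anosov maps of the torus: a cat map followed by a shear
in momentum and a shear in position. The shears are drawn once from a
Gaussian measure and do not depend on Planck's constant $1/N$. Almost
surely, every eigenfunction of the quantum map has a complex Gaussian
value distribution as $N\to\infty$, and distinct eigenfunctions become
statistically independent. No eigenfunction and no value of $N$ is
excluded.

The main step is a delocalization theorem. When phase space is divided
into cells, down to almost the Planck scale, an eigenfunction must spread
over many more cells than the square root of their number. We prove this
by estimating high moments of the propagator far beyond the Ehrenfest
time.
\end{abstract}

\maketitle

\section{Introduction}

Berry's random wave conjecture \cite{Be} predicts that the eigenfunctions
of a classically chaotic system resemble a Gaussian random field. The
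values of one eigenfunction should be normally distributed, and different
eigenfunctions should be independent. There is much numerical evidence
for this \cite{HR,Ba}. For a fixed chaotic system, however, the known
theorems concern arithmetic models, where the answer can be different.
For the quantized cat map \cite{HB}, Kurlberg and Rudnick \cite{KR} showed
that at split primes the Hecke eigenfunctions are uniformly bounded and
that, apart from two of them, their amplitudes are independent with a
semi-circle law. They remarked that the Gaussian law seemed out of reach
for modular surfaces, and all the more for a generic system.

In this paper we establish the Gaussian law for generic nonlinear
perturbations of a cat map. We first describe the maps and then state the
results.

\subsection{The maps}
Let $\T=\R/\Z$, fix an even integer $\tau\ge4$, and let
$A(q,p)=(p,\tau p-q)$. For real functions $V_1,V_2$ on $\T$ put
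\[
\begin{gathered}
\Phi=\Sigma_1\circ\Sigma_2\circ A,\\
\Sigma_1(q,p)=(q-V_1'(p),p),\qquad \Sigma_2(q,p)=(q,p+V_2'(q)).
\end{gathered}
\]
Cat maps perturbed by shears are a standard model of generic quantum
chaos \cite{BO,KM,Ba}. The map $\Phi$ preserves area, and it is Anosov if
\begin{equation}\label{anosov}
\tau+V_1''(x)+V_2''(x)>3\qquad\text{for all }x.
\end{equation}
Its quantization $U_N(\Phi)$ is a unitary operator on $L^2(\Z/N\Z)$,
recalled in section~\ref{background}. Eigenfunctions are normalized by
$\frac1N\sum_Q|\varphi(Q)|^2=1$.

We take $V_1,V_2$ to be independent copies of the series
$\sum_{n\ge0}\sigma_n(a_n\cos2\pi nx+b_n\sin2\pi nx)$, where $a_n,b_n$
are independent standard Gaussians, all $\sigma_n$ are positive, and
\begin{equation}\label{sigma}
\exp\bigl(-(\log n)^{11/10}\bigr)\ll\sigma_n\ll n^{-22}\qquad(n\ge1).
\end{equation}
The event \eqref{anosov} has positive probability. If $\sigma_n$ decays
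faster than every power, as \eqref{sigma} permits, then $\Phi$ is
$C^\infty$ and the law of $(V_1,V_2)$ has full support in
$C^\infty(\T)^2$.

\subsection{Value distribution}
Our main result is:

\begin{thm}\label{thm:value}
Almost surely on the event \eqref{anosov}, the following holds. Fix
$r\ge1$ and $d\ge0$, and for each $N\ge r$ let
$\varphi_1,\dots,\varphi_r$ be any orthonormal eigenfunctions of
$U_N(\Phi)$. If $Q$ is uniformly distributed modulo $N$, then as
$N\to\infty$ the variables
\[
\varphi_a(Q+l),\qquad 1\le a\le r,\quad |l|\le d,
\]
converge jointly in distribution to independent standard complex
Gaussians. In particular, for any intervals
$I_1,\dots,I_r\subset[0,\infty)$,
\[
\frac1N\#\{Q\bmod N:|\varphi_a(Q)|\in I_a\text{ for all }a\}
\to\prod_{a=1}^r\int_{I_a}2ue^{-u^2}\,du .
\]
\end{thm}

Thus both the semi-circle law and the uniform boundedness found in
\cite{KR} disappear under a generic perturbation, while independence
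survives. The spectrum is almost surely simple (Lemma~\ref{simple}), so
no randomness enters through a choice of eigenbasis.

\subsection{Delocalization}
The two shears play different roles. Put
\[
V=V_1+V_2,\qquad S=(V_1-V_2)/2 .
\]
These are independent. The operator $U_N(\Phi)$ is conjugate to an
operator $U_V$ depending only on $V$, and $S$ determines the family of
curves along which the eigenfunctions of $U_V$ are observed.

Randomness of these curves does not suffice for a Gaussian law, even for
an equidistributed state. A superposition of $o(\sqrt N)$ coherent states
occupies $o(N)$ sites whichever curves are used, so its value
distribution tends to a point mass at zero. One must show that
eigenfunctions are more spread out than this. The square root is the
threshold reached by the entropy method of Anantharaman and Nonnenmacher
\cite{An,AN}, and for linear cat maps half of the mass can lie at a
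single point \cite{FND}. The second part of the next theorem goes past
this threshold. We write $\LL=\log N$, and $\mu_\psi$ for the Husimi
measure of $\psi$, a probability measure on $\TT$.

\begin{thm}\label{thm:deloc}
Almost surely on the event \eqref{anosov}, for all large $N$:
\begin{enumerate}
\item If $\psi$ is a unit vector in the span of two eigenfunctions of
$U_V$, then $|\widehat\mu_\psi(n)|\le e^{-\sqrt\LL}$ for all $n\in\Z^2$
with $0<|n|\le e^{\sqrt\LL}$.
\item Let $L$ be a power of $2$ with
$\exp(2\LL^{0.45})\le L\le\sqrt N\LL^{-22}$, and divide $\TT$ into $L^2$
equal squares. For every eigenfunction $\psi$ of $U_V$, every union of at
most $L\exp(\frac14\LL^{1/5})$ squares has $\mu_\psi$-measure at most
$\LL^{-2}$.
\end{enumerate}
\end{thm}

The gain over $L$ comes from averaging the propagator over times of order
$T=\exp(\LL^{1/5})$. For generic $V$ there is square-root cancellation
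among classical orbits of these lengths, so the averaging saves a factor
of about $\sqrt T$.

\subsection{Comparison with other models}
Gaussian laws are known for eigenvectors of Wigner matrices \cite{BY} and
random regular graphs \cite{BS}, for random bases of degenerate
eigenspaces \cite{Sh}, and for certain eigenfunctions on flat tori
\cite{Bo}. For smooth chaotic systems the closest results are those of
Ingremeau and Rivera \cite{IR} and Ingremeau and Vogel \cite{IV1}. They
treat Lagrangian states propagated for a long time, rather than
eigenfunctions. In \cite{IV2}, supremum norms of eigenfunctions are
improved by conjugating the Laplacian with a random propagator that
depends on Planck's constant. Our use of $S$ is related to this idea.
Theorem~\ref{thm:value} appears to be the first Gaussian law for the
eigenfunctions of a fixed smooth Anosov system.

We use several other ideas from earlier work. Weak noise has been used to
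randomize the phases of long orbits in \cite{Go,IV1,Mo}, and orbit
expansions for quantum maps beyond the Ehrenfest time appear in
\cite{Fa}. Partner orbits and their encounters come from \cite{SR}. The
strategy of following an eigenfunction through a long sequence of cells
is that of \cite{An}. Section~\ref{sec:value} combines the energy method
for projections \cite{Ka} with the $L^4$ argument of Fefferman and
C\'ordoba \cite{Fe,Co}.

We treat only the matrices $A$ above, and both shears are essential to
the proof. We do not prove the Gaussian law for a single shear or for
Laplacians, nor the convergence of moments beyond the second.

\section{Background}\label{background}

We write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x$ to
$\Z$. Degrees of trigonometric polynomials and the size $|n|$ of a
frequency are taken in the maximum norm. Constants $C,c>0$ may change from
line to line, and $N$ is always large.

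\subsection{Dynamics}
The inner product on $L^2(\Z/N\Z)$ and all $L^p$ norms are taken with
respect to the uniform probability measure. We identify $Q$ with the point
$x=Q/N$ of $\T$. Let
\[
\FF\psi(Q)=N^{-1/2}\sum_{Q'}e(-QQ'/N)\psi(Q'),
\]
and let $D_f$ be multiplication by $e(Nf(x))$. The quantum map is the
product of the quantizations of $\Sigma_1$, $\Sigma_2$ and $A$:
\[
U_N(\Phi)=(\FF^{-1}D_{V_1}\FF)\,D_{V_2}\,(D_{\tau x^2/2}\FF).
\]
Put $W(x)=\tau x^2/2+V(x)$ and $U_V=D_W\FF$. Conjugation by
$D_{\tau x^2/2+V_2}\FF$ takes $U_N(\Phi)$ to $U_V$. Hence the
eigenfunctions $\varphi$ of $U_N(\Phi)$ and $\psi$ of $U_V$ are related by
\begin{equation}\label{relation}
\varphi=\FF^{-1}D_\Theta\psi,\qquad \Theta=-\tau x^2/2-V/2+S .
\end{equation}
Likewise $\Phi$ is conjugate to $\Psi(x,x')=(x',W'(x')-x)$.

\begin{lem}\label{simple}
Almost surely $U_V$ has simple spectrum for every $N$.
\end{lem}
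\begin{proof}
The vector $(V(Q/N))_Q$ is a nondegenerate Gaussian. So it suffices to
show that the discriminant of the characteristic polynomial of $D\FF$, as
a polynomial in the entries of a diagonal matrix $D$, is not identically
zero. Take $D=\operatorname{diag}(1,\epsilon,\dots,\epsilon^{N-1})$. The
leading principal minors of $\FF$ are nonzero Vandermonde determinants, so
the $k$-th symmetric function of the eigenvalues has exact order
$\epsilon^{k(k-1)/2}$ as $\epsilon\to0$. The eigenvalues then have the
distinct orders $1,\epsilon,\dots,\epsilon^{N-1}$.
\end{proof}

\subsection{Observables}
Let $e_n(x,x')=e(n_1x+n_2x')$. Define
\[
\Op(e_n)\psi(Q)=e(n_1(Q+n_2)/N)\,\psi(Q+n_2),
\]
and extend linearly to trigonometric polynomials $h$. The $(Q',Q)$ entry
of $U_V\Op(h)$ is then that of $U_V$ multiplied by $h(Q/N,Q'/N)$.

Fix a nonzero real $\phi\in C_c^\infty(-1,1)$. For
$y=(a/N,b/N)\in\TT$ let $\phi_y$ be the unit vector proportional to
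$\phi((Q-a)/\sqrt N)e(bQ/N)$, where $|Q-a|\le N/2$. Put
\[
\Op^+(h)\psi=\frac1N\sum_yh(y)\langle\psi,\phi_y\rangle\phi_y,\qquad
\mu_\psi=\frac1N\sum_y|\langle\psi,\phi_y\rangle|^2\delta_y .
\]
Then $\Op^+$ is positive and $\Op^+(1)=1$. Hence
$\|\Op^+(h)\|\le\|h\|_\infty$ and
$\|\Op^+(1_E)\psi\|_2^2\le\mu_\psi(E)$.

\begin{lem}\label{antiwick}
If $h$ has degree at most $L\le c\sqrt N$, then
\[
\|\Op(h)-\Op^+(h)\|\ll LN^{-1/2}\|h\|_\infty .
\]
\end{lem}
\begin{proof}
Summing over $b$ gives $\Op^+(e_n)=\Omega(n/\sqrt N)\Op(e_n)$ for
$|n|\le\sqrt N$, where $\Omega(\zeta)$ is proportional to
$\sum_ve(-\zeta_1v/\sqrt N)\phi(v/\sqrt N)\phi(v/\sqrt N-\zeta_2)$ and
$\Omega(0)=1$. The derivatives of $\Omega$ are bounded uniformly in $N$.
Thus $\Op(h)-\Op^+(h)=\Op^+(g)$, where $g$ is obtained from $h$ by the
Fourier multiplier $\Omega(n/\sqrt N)^{-1}-1$. After a smooth cutoff at
frequency $2L$, this multiplier has a kernel of $L^1$ norm $O(L/\sqrt N)$.
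\end{proof}

\subsection{Adding noise}
For $h=\sum(a_n\cos2\pi nx+b_n\sin2\pi nx)$ put
$\|h\|_\sigma^2=\sum(a_n^2+b_n^2)/\sigma_n^2$. By \eqref{sigma},
$\|h\|_{C^{20}}\ll\|h\|_\sigma$. The next lemma lets us add to $V$ or $S$
any convenient small noise, chosen according to $N$.

\begin{lem}\label{shift}
Let $h$ be a random function, independent of $V$, such that
$\|h\|_\sigma\le1/\LL$ with probability at least $1/2$. For every Borel
set $\mathcal B$,
\[
\Prob(V\in\mathcal B)^2\ll\Prob(V+h\in\mathcal B,\ \|h\|_\sigma\le1/\LL).
\]
The same holds with $S$ in place of $V$.
\end{lem}
\begin{proof}
For fixed $h$, the Cameron--Martin formula shows that the density of the
law of $V$ with respect to that of $V+h$ has second moment
$\exp(O(\|h\|_\sigma^2))$. Apply Cauchy--Schwarz and average over $h$.
\end{proof}

\section{A counting problem for classical orbits}\label{sec:count}

In this section and the next, $V$ is a fixed real trigonometric polynomial
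satisfying
\begin{equation}\label{class}
\deg V\le N^{1/3},\qquad|\widehat V(n)|\le B|n|^{-20}\ \ (n\neq0),
\qquad W''\ge3 .
\end{equation}
Constants may depend on $B$ and $\tau$. We put
\[
\lambda=2.6,\qquad\ell=\lceil3\LL\rceil,\qquad
K=\lceil\exp(\LL^{0.9})\rceil,\qquad\delta=K^{-1/2}.
\]
Note that $\lambda+\lambda^{-1}<3$ and $\lambda^{-\ell}\le N^{-2}$.

\subsection{Paths}
Fix $t\ge\ell$ and $x_0,x_t\in\T$. A \emph{path} is a sequence
$w=(x_0,\dots,x_t)$ in $\T$, with these endpoints, such that
\[
x_{s-1}+x_{s+1}=W'(x_s)\qquad(0<s<t).
\]
Thus $y_s=(x_s,x_{s+1})$ is an orbit of $\Psi$. The real solutions of the
recurrence are the critical points in $x_1,\dots,x_{t-1}$ of
\[
\Act(x)=\sum_{s=1}^{t-1}W(x_s)-\sum_{s=0}^{t-1}x_sx_{s+1}.
\]
The Hessian of $\Act$ is everywhere at least the identity, so there is
exactly one real solution with given real endpoints. Let $H_w$ be the
Hessian at $w$ and $J_w=\det H_w$. Then
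\begin{equation}\label{jacobian}
J_w=\frac{\partial x_t}{\partial x_1}=\prod_{s=1}^{t-1}\rho_s,\qquad
\rho_1=W''(x_1),\quad\rho_s=W''(x_s)-\frac1{\rho_{s-1}} .
\end{equation}
All $\rho_s$ are at least $\lambda$, so this recursion is a contraction.
Consequently $\log J_w$ changes by $O(\sum|d_s|)$ when the $x_s$ are
changed by $d_s$, and by $O(1)$ when the recursion is restarted at some
time.

The difference of two real solutions satisfies $d_{s-1}+d_{s+1}=c_sd_s$
with $c_s\ge3$. By the maximum principle,
\begin{equation}\label{maxprin}
|d_s|\le|d_a|\lambda^{a-s}+|d_{a'}|\lambda^{s-a'}\qquad(a\le s\le a').
\end{equation}
In particular there is $\epsilon_0>0$ such that two paths which stay
within $\epsilon_0$ of each other are equal.

The next lemma compares the weights $J_w^{-1}$ with Lebesgue measure and
makes different parts of a path independent. Cut $[0,t]$ into $p$
intervals of length at least $2$. For $\mathbf y\in(\TT)^p$, let
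$\tilde x_s(\mathbf y)$ be defined on the $i$-th interval by the orbit
starting at the $i$-th component of $\mathbf y$.

\begin{lem}\label{cut}
There are sets $\Omega_w\subset(\TT)^p$ of measure at least
$N^{-4}C^{-p}J_w^{-1}$ such that each $\mathbf y$ lies in at most $C^p$ of
them, and $\|\tilde x_s(\mathbf y)-x_s\|\le2N^{-2}$ whenever
$\mathbf y\in\Omega_w$ and $s$ is at distance at least $\ell$ from the
$p-1$ cuts.
\end{lem}
\begin{proof}
Lift each piece of $w$ to a real solution. Move each of its two endpoints
by an amount in $[0,1)$, or in $[0,N^{-2})$ if the endpoint is at time $0$
or $t$, and solve the recurrence again. Let $\Omega_w$ be the set of
initial data so obtained. The approximation follows from \eqref{maxprin}.
On each piece the map from the two displacements to the initial data is
injective modulo $1$, and its Jacobian is the reciprocal of the
determinant $J$ of the new piece. So \eqref{jacobian} and \eqref{maxprin}
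give the bound for the measure. Finally, paths whose sets share a point
are $\epsilon_0$-close except at $O(p)$ times near the cuts. They are
therefore determined by their positions at those times up to
$\epsilon_0$.
\end{proof}

\begin{lem}\label{linear}
Let $x_s(y)$ be the orbit of $y\in\TT$, and let $\Lambda=\sum\pm x_s$ be a
sum over a nonempty finite set of times. Uniformly in the set, the signs
and $a\in\T$, the set $\{y:\|\Lambda(y)-a\|\le\kappa\}$ has measure
$O(\kappa)$.
\end{lem}
\begin{proof}
As $\Psi$ preserves area, we may assume that the times are positive. Fix
$x_0$, let $x_1$ run over $[0,1]$, and put
$u_s=\partial x_s/\partial x_1$. Then $u_{s+1}\ge\lambda u_s$. If $s$ is
the last time in the sum, it follows that
$u_s/3\le|\partial\Lambda/\partial x_1|\le2u_s$. By \eqref{jacobian},
$u_s$ varies by a bounded factor on any interval where $x_s$ varies by
$O(1)$. The claim follows.
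\end{proof}

We also need mixing, uniformly for the maps \eqref{class}. These lie in a
$C^4$-compact set of transitive, area preserving Anosov maps. By the
spectral gap and stability theorems of Gou\"ezel and Liverani
\cite[\S2 and Lemma 3.2]{GL}, on a suitable Banach space of distributions
the $T$-th power of the transfer operator is $\Pi+R$, where
$\Pi h=\int h$ and $\|R\|\le C\theta^{2T}$. Multiplication by $g$ has norm
at most $C\|g\|_{C^2}$, and $C$ and $\theta<1$ are uniform. Expanding a
product of such operators gives, for $g\ge0$,
\begin{equation}\label{mixing}
\int_{\TT}\prod_{i=1}^kg\circ\Psi^{iT}\le
\Bigl(\int g+C\theta^T\|g\|_{C^2}\Bigr)^k .
\end{equation}

\subsection{Partners}
A \emph{family} $\w=(w_1,\dots,w_m)$ consists of $m$ paths. Its points
$x_\alpha$ are indexed by $\{1,\dots,m\}\times\{0,\dots,t\}$, a set of
size $M=m(t+1)$. Addition and distance of indices refer to time within one
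path. Two families are \emph{partners}, $\w\sim\w'$, if there is a
permutation $\pi$ of the indices, fixing the endpoints, with
$\|x'_\alpha-x_{\pi\alpha}\|\le\delta$ for all $\alpha$.

Fix $j\ge0$ points $c_1,\dots,c_j\in\TT$ and a number $\kappa$ such that
\begin{equation}\label{kappa}
\LL^{1/5}\log M\le\log(1/\kappa)\le\LL^{0.8}.
\end{equation}
Call an index $\beta$ \emph{special} for $\w$ if one of the following
holds:
\begin{itemize}
\item $\beta$ is an endpoint;
\item $x_\beta$ is within $\kappa$ of the first coordinate of some $c_i$;
\item there are indices $\alpha\ne\gamma$ with
$\{\alpha,\gamma\}\ne\{\beta-1,\beta+1\}$ and
\[
\|x_\alpha+x_\gamma-x_{\beta-1}-x_{\beta+1}\|\le\kappa .
\]
\end{itemize}
Divide each path into blocks of $\ell$ consecutive indices, the last one
possibly shorter. Let $b(\w)$ be the number of blocks containing a special
index.

\begin{lem}\label{partners}
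If $b(\w)\le b$, then $\w$ has at most
\[
\Xi(b)=(\ell b)^{Cb\LL^{1/10}}
\]
partners $\w'$ with $b(\w')\le b$.
\end{lem}
\begin{proof}
Fix $\pi$ for each such partner. Call $\alpha$ a \emph{break} if it is an
endpoint or if
$\{\pi(\alpha-1),\pi(\alpha+1)\}\ne\{\pi\alpha-1,\pi\alpha+1\}$. At an
interior index the recurrence gives
\[
x'_{\alpha-1}+x'_{\alpha+1}=x_{\pi\alpha-1}+x_{\pi\alpha+1}+O(\delta).
\]
Hence if $\alpha$ is a break, then $\alpha$ is special for $\w'$ and
$\pi\alpha$ is special for $\w$. Between two consecutive breaks, $\pi$ is
a translation or a reflection.

Let $\ell_0=\lfloor c\LL^{0.9}\rfloor$, with $c$ so small that an error
$\delta$ in two consecutive points stays below $\epsilon_0/2$ for $\ell_0$
steps. In each path of $\w'$ select breaks $0=a_0<a_1<\dots$, ending at
$t$, as follows. Let $a_{i+1}$ be the last break in $(a_i,a_i+\ell_0]$ if
there is one, and the first break after $a_i$ otherwise. Then
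$a_{i+2}>a_i+\ell_0$, so $O(b\ell/\ell_0)=O(b\LL^{1/10})$ breaks are
selected in all.

For each selected break record $\pi(a_i)$ and, if $a_i<t$, also
$\pi(a_i+1)$ and $\min(a_{i+1}-a_i,\ell_0+1)$. Both recorded indices are
special for $\w$ or adjacent to a special index, so each record takes at
most $(\ell b)^C$ values. If $a_{i+1}-a_i\le\ell_0$, the record determines
$\w'$ on $[a_i,a_{i+1}]$ up to $\epsilon_0/2$. Otherwise $\w'$ follows the
part of $\w$ between $\pi(a_i)$ and $\pi(a_{i+1})$, which determines both
the length of the interval and the points up to $\delta$. So the records
determine $\w'$.
\end{proof}

Since $\ell b\le2M$ for all values of $b$ that occur, \eqref{kappa} gives
\begin{equation}\label{xismall}
\Xi(b)\le\kappa^{-Cb\LL^{-1/10}} .
\end{equation}

\subsection{Special blocks are rare}
Let $1\le L\le\sqrt N$ and $F_c(y)=(1+L|y-c|)^{-3}$, so that
$\int F_c\ll L^{-2}$. In each of the $m$ paths mark $j$ times, at distance
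at least $100\ell$ from each other and from the endpoints. Let $G(\w)$ be
the product, over the $m$ paths, of
$J_w^{-1}F_{c_1}(y_{s_1})\cdots F_{c_j}(y_{s_j})$, where $s_1<\dots<s_j$
are the marks on that path.

\begin{lem}\label{rare}
Put $b_0=C(j+1)m$, and let $\epsilon_b=1$ for $b<b_0$ and
$\epsilon_b=\kappa^{cb}$ for $b\ge b_0$. Then
\[
\sum_{b(\w)=b}G(\w)\le\bigl(N^4C^{j+1}L^{-2j}\bigr)^m\epsilon_b .
\]
\end{lem}
\begin{proof}
Cutting at distance $2\ell$ on either side of each mark and applying
Lemma~\ref{cut} gives the bound without $\epsilon_b$.

Suppose $b(\w)=b\ge b_0$. We can choose $b/2$ special indices $\beta$, in
distinct blocks and at distance more than $20\ell$ from the marks and
endpoints. For each fix a witness: a point $c_i$ or a pair
$\alpha,\gamma$. Draw an arrow from $\beta$ to another chosen index
$\beta'$ if $\beta$, $\alpha$ or $\gamma$ is within $20\ell$ of $\beta'$.
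This graph has bounded out-degree, so it has an independent set of size
$\gg b$. We keep only that set.

For $R\in\{2\ell,4\ell,6\ell\}$, consider the cuts at distance $R$ on
either side of each mark and each remaining $\beta$. An index in a witness
is at distance less than $\ell$ from these cuts for at most one value of
$R$. So for some $R$, a third of the $\beta$ have witnesses at distance at
least $\ell$ from all cuts. Keep $p=\lceil cb\rceil$ of these, and discard
the others with their cuts.

There are at most $M^{4p}$ possibilities for $R$, the $p$ indices and
their witnesses. Fix one, and apply Lemma~\ref{cut} to each path. At the
cost of a factor $N^{4m}C^{(j+1)m+p}$, the sum becomes an integral over
independent orbits, one for each piece, and the $p$ conditions hold with
$2\kappa$ in place of $\kappa$. Fix all the pieces except the $p$ that
contain an index $\beta$. The condition at $\beta$ then involves only its
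own piece. It has the form in Lemma~\ref{linear}, because at least one of
the terms $x_{\beta\pm1}$ does not cancel, or else the condition is on
$x_\beta$ alone. These integrations contribute $(C\kappa)^p$, and the
pieces containing the marks then contribute $(CL^{-2})^{jm}$. Finally
$(CM^4\kappa)^p\le\kappa^{p/2}$ by \eqref{kappa}.
\end{proof}

\section{Moments of the propagator}

We keep the notation of section~\ref{sec:count}, and take
$x_0,x_t\in N^{-1}\Z$. By \eqref{kappa}, $M\le\exp(\LL^{0.6})$.

\subsection{A sum over paths}
Put $\rho=N^{-2/5}$. For a path $w$, let $u\in\R^{t-1}$ be a centered
Gaussian vector with covariance $(4\pi NH_w)^{-1}$. Let $\gamma_w$ be the
law of $w+(1+i)u$, restricted to $|u|\le\rho$. The covariance is at most
$1/N$, so for any set $E$ of coordinates
\begin{equation}\label{mgf}
\E\exp\Bigl(C\sqrt N\sum_{s\in E}|u_s|\Bigr)\le(2e^{C^2/2})^{|E|}.
\end{equation}

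\begin{lem}\label{phase}
There are complex measures $\omega_w$, supported where
$|\Im x|\le\rho$, such that for every entire $\Z^{t-1}$-periodic function
$g$,
\[
N^{-(t-1)/2}\sum_{x\in(N^{-1}\Z/\Z)^{t-1}}e(N\Act(x))g(x)
=\sum_w\int g\,d\omega_w .
\]
Moreover $|\omega_w|\le2J_w^{-1/2}\gamma_w+\omega'_w$, where $\omega'_w$
has mass at most $\exp(-N^{1/6})$. There are at most $\tau^t$ paths.
\end{lem}
\begin{proof}
Let $H_0$ be the Hessian for $V=0$. For $\mathbf n\in\Z^{t-1}$, the
function $\Act_{\mathbf n}(x)=\Act(x)-\mathbf n\cdot x$ has a unique
critical point $x^*$. This gives a bijection between
$\Z^{t-1}/H_0\Z^{t-1}$ and the paths, whose number is therefore
$\det H_0\le\tau^t$.

As $\tau$ is even,
$e(N\Act(x+\mathbf k))=e(N\Act(x))e(NH_0\mathbf k\cdot x)$ for integer
$\mathbf k$. Let $\varpi$ be the convolution of the indicator of the unit
cube with $e^{-\pi|x|^2}$. It is entire and its integer translates sum to
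$1$. We insert $\varpi$, unfold the sum and apply Poisson summation. The
left-hand side becomes
\[
N^{(t-1)/2}\sum_{\mathbf n\bmod H_0}\ \sum_{\mathbf k\in\Z^{t-1}}
\int_{\R^{t-1}}e(N\Act_{\mathbf n}(x))g(x)\varpi(x-\mathbf k)\,dx .
\]
Move each integral to the contour
\[
x=x^*+u+iu\min(1,\rho/|u|),\qquad u\in\R^{t-1}.
\]
By \eqref{class}, $V'''$ is bounded for $|\Im x|\le\rho$. Taylor's formula
and convexity therefore give
\[
\begin{aligned}
\Im\Act_{\mathbf n}(x)&=u\cdot H_wu+O(\rho^3)&&(|u|\le\rho),\\
\Im\Act_{\mathbf n}(x)&\ge\rho|u|-O(\rho^3)&&(|u|>\rho).
\end{aligned}
\]
We may thus sum over $\mathbf k$ under the integral, which removes
$\varpi$. Let $\omega_w$ be $N^{(t-1)/2}e(N\Act_{\mathbf n})\,dx$ on the
contour. The Jacobian of the contour has modulus $2^{(t-1)/2}$ for
$|u|\le\rho$, and at most this elsewhere. Now $N\rho^3\to0$ and
\[
(2N)^{(t-1)/2}\int e^{-2\pi Nu\cdot H_wu}\,du=J_w^{-1/2},
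\]
which gives the bound on $|u|\le\rho$. The rest has mass at most
$N^{Ct}\exp(-N\rho^2)\le\exp(-N^{1/6})$.
\end{proof}

\subsection{Averaging over the noise}
Let
\[
\xi(x)=\sqrt K\sum_{n=1}^K(a_n\cos2\pi nx+b_n\sin2\pi nx),
\]
with new independent standard Gaussians $a_n,b_n$. For a trigonometric
polynomial $f(x_0,\dots,x_t)$ put
\[
X_f=N^{-(t-1)/2}\sum_{x\in(N^{-1}\Z/\Z)^{t-1}}
e\Bigl(N\Act(x)+\sum_{s=1}^{t-1}\xi(x_s)\Bigr)f(x).
\]
Up to a factor of modulus $N^{-1/2}$, $X_1$ is an entry of the $t$-th
power of $U_{V+\xi/N}$. Inserting $\Op(h)$ at time $s<t$ multiplies $f$ by
$h(x_s,x_{s+1})$.

\begin{prop}\label{moments}
Suppose $f$ has degree at most $\sqrt N$ and $|f|\le2^t$ on $\T^{t+1}$.
Put $F(w)=\int|f|\,d\gamma_w$, and define $A_b\ge0$ by
\[
A_b^2=\sum_{b(\w)=b}\ \prod_{i=1}^mJ_{w_i}^{-1}F(w_i)^2 .
\]
Then
\[
\E|X_f|^{2m}\le C^m\Bigl(\sum_b\Xi(b)A_b\Bigr)^2+e^{-K}.
\]
\end{prop}
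\begin{proof}
Apply Lemma~\ref{phase} to $m$ copies of $X_f$ and $m$ copies of its
conjugate, and take the expectation. We get a sum over pairs of families
$\w,\w'$ of integrals over complex points $\zeta_\alpha,\zeta'_\alpha$.
The noise is replaced by the factor
\[
\mathcal G=\exp\Bigl(-2\pi^2K\sum_{n=1}^K\nu(n)\nu(-n)\Bigr),\qquad
\nu(n)=\sum_\alpha\bigl(e(n\zeta_\alpha)-e(n\bar\zeta'_\alpha)\bigr),
\]
where $\alpha$ runs over the interior indices. On the contours,
$|\mathcal G|\le\exp(K^3)$ and $|f|\le2^t\exp(2\pi t\rho\sqrt N)$. Hence
the terms involving some $\omega'_w$ total at most
$\exp(-\frac12N^{1/6})$. In the other terms all points are within
$2\rho$ of the real paths, so $|\mathcal G|\le2\mathcal G^*$, where
$\mathcal G^*\le1$ is the value at $\w,\w'$.

Suppose that $\w$ and $\w'$ are not partners. Divide their interior points
into clusters by cutting the circle at every gap of length at least
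$\delta/2M$. Each cluster has diameter at most $\delta$, so some cluster
contains different numbers of points from the two families. Take an arc
containing just this cluster, with ends at distance at least $\delta/4M$
from all the points, and convolve its indicator with the Fej\'er kernel of
order $K$. The result has $L^2$ norm at most $1$. Its sums over the two
families differ by at least $1-O(M^2/K\delta)\ge1/2$. Since $\nu(0)=0$,
Cauchy--Schwarz gives $\sum_{n=1}^K|\nu(n)|^2\ge1/8$ at $\w,\w'$, and so
$\mathcal G^*\le e^{-2K}$. By \eqref{mgf}, $F(w)\le C^t$. Such pairs
therefore contribute at most $C^Me^{-2K}$.

Finally consider partners with $b(\w)=b\ge b'=b(\w')$. By
Lemma~\ref{partners} they form a bipartite graph of degree at most
$\Xi(b)$, so they contribute at most $C^m\Xi(b)A_bA_{b'}$. The case
$b\le b'$ is symmetric. Summing over $b$ and $b'$ finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:deloc}}

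\subsection{From norms to expectation values}
The following lemma turns a bound for a long product of operators into
information about all eigenfunctions at once.

\begin{lem}\label{analytic}
Let $k\ge2$ and $k^{-1/2}\le\eta\le1$. Let $\UU$ be a contraction and
$\psi$ a unit vector with $\|\UU\psi-\psi\|_2\le k^{-3}$. Let $P_0$ be a
self-adjoint contraction and $\|P-P_0\|\le k^{-3}$. Put
\[
\mathcal M(z)=\UU\bigl((1+zP)\UU\bigr)^k .
\]
If $\|\mathcal M(z)\|\le\exp(Ck\eta^2)$ for $|z|\le\eta$, then
$|\langle P_0\psi,\psi\rangle|\ll_C\eta$.
\end{lem}
\begin{proof}
Let $g(z)=e^{kz^2}\langle\mathcal M(z)\psi,\psi\rangle$. For real $y$ with
$|y|\le\eta$ we have $\|1+iyP\|\le(1+y^2)^{1/2}+k^{-3}$, so
$\log|g(iy)|\le k^{-2}$. On the disc $|z|\le\eta$ we have
$\log|g|\ll k\eta^2$. In either half of this disc, the harmonic measure of
the semicircle at a real point $x$ is $O(|x|/\eta)$. Since $\log|g|$ is
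subharmonic, $\log|g(\pm k^{-2})|\le O(\eta/k)$.

On the other hand, for $i\le k+1$ we have
$\|\UU^i\psi-\psi\|_2\ll k^{-2}$, and therefore
$\|(\UU^*)^i\psi-\psi\|_2\ll k^{-1}$. Expanding in $z$ gives
\[
g(\pm k^{-2})=1\pm k^{-1}\langle P_0\psi,\psi\rangle+O(k^{-2}).
\]
Comparing the two estimates proves the lemma.
\end{proof}

Let $\mathcal V_B$ be the set of $V$ with $\|V\|_{C^{20}}\le B$ and
$\tau+V''\ge3+1/B$. In the next two subsections we fix
$V\in\mathcal V_B$. We show that both conclusions of
Theorem~\ref{thm:deloc} hold for $U_{V+\xi/N}$ with probability
$1-O(N^{-6})$, uniformly in $V$.

Let $V^\flat$ be the Fourier truncation of $V$ at degree $N^{1/3}$. It
satisfies \eqref{class}, and we apply the last two sections to it. Put
$U=U_{V^\flat+\xi/N}$. Then $\|U-U_{V+\xi/N}\|\le N^{-5}$, an error which
is negligible over $N^{o(1)}$ steps.

\subsection{Equidistribution}
Take $\eta=e^{-2\sqrt\LL}$ and $k=\lceil\LL\eta^{-2}\rceil$. Let $h$ be
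the real or imaginary part of $e_n$, where $0<|n|\le e^{\sqrt\LL}$. For an
integer $T$ with $\LL^2\le T\le k^9$, form $\mathcal M(z)$ with $\UU=U^T$
and $P=\Op(h)$. Its entries are given by $X_f$ with
\[
t=(k+1)T,\qquad f=\prod_{i=1}^k\bigl(1+zh(y_{iT})\bigr).
\]
We use Proposition~\ref{moments} with $m=1$, $j=0$ and
$\kappa=\exp(-\LL^{0.8})$, which satisfy \eqref{kappa}. For
$|z|\le2\eta$ we have $F(w)\le2|f(w)|$, because
$ke^{\sqrt\LL}\rho\to0$. As $h$ has mean zero,
$\int|1+zh|^4\le1+C\eta^2$. Lemma~\ref{cut} with $p=1$ and \eqref{mixing}
now give
\[
\sum_wJ_w^{-1}F(w)^4\ll N^4\exp(Ck\eta^2).
\]
By Cauchy--Schwarz and Lemma~\ref{rare},
$A_b\ll N^2\exp(Ck\eta^2)\epsilon_b^{1/4}$. We have $\Xi(b)\le N$ for
$b<b_0$, and \eqref{xismall} controls the larger $b$. Since
$k\eta^2\ge\LL$, powers of $N$ can be absorbed, and we obtain
\[
\E\|\mathcal M(z)\|^2\le\exp(Ck\eta^2)\qquad(|z|\le2\eta).
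\]
The supremum of $\|\mathcal M(z)\|^2$ on $|z|\le\eta$ is at most three
times its mean on $|z|=2\eta$. By Markov's inequality, with probability
$1-O(N^{-6})$ we have $\|\mathcal M(z)\|\le\exp(C'k\eta^2)$ for all
$|z|\le\eta$ and all the $N^{o(1)}$ choices of $h$ and $T$.

Let $\psi$ be a unit vector in the span of two eigenfunctions, with
eigenvalues $e(\theta_1)$ and $e(\theta_2)$. By Dirichlet's theorem there
is a multiple $T$ of $\lceil\LL^2\rceil$ in our range with
$\|T\theta_1\|,\|T\theta_2\|\le k^{-4}$. Then
$\|U^T\psi-\psi\|_2\le k^{-3}$. By Lemma~\ref{antiwick} we can apply
Lemma~\ref{analytic} with $P_0=\Op^+(h)$. It gives
$\int h\,d\mu_\psi\ll\eta$, which proves part (1).

\subsection{Sparse sets of squares}
Now take
\[
\begin{gathered}
T=\lceil\exp(\LL^{1/5})\rceil,\qquad k=\lceil\LL^7\rceil,\qquad
\eta=\LL^{-3},\\
m=\lceil\LL\rceil,\qquad\kappa=\exp(-\LL^{0.45}).
\end{gathered}
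\]
Then \eqref{kappa} holds for $t\le2(k+1)T$, and $L\ge\kappa^{-2}$.

Choose a Schwartz function $\chi_0\ge0$, positive on $[-1,1]$, whose
Fourier transform is supported in $(-1,1)$ and equals $1$ at $0$. For the
center $c$ of a square, let $\chi_c$ be the periodization of
$\chi_0(Lx)\chi_0(Lx')$ translated to $c$. These are nonnegative
trigonometric polynomials of degree less than $L$. They sum to $1$, and
$\chi_c\gg1$ on its square. By the Paley--Wiener theorem, for real $y$ and
complex $\zeta$,
\begin{equation}\label{paley}
|\chi_c(y+\zeta)|\ll F_c(y)e^{CL|\zeta|}.
\end{equation}

Let $\psi$ be an eigenfunction with eigenvalue $e(\theta)$, and let
$\mathcal W$ be a set of at most $LT^{1/4}$ centers. Form $\mathcal M(z)$
with
\[
\UU=\frac1T\sum_{T\le s<2T}e(-s\theta)U^s,\qquad
P=\sum_{c\in\mathcal W}\Op(\chi_c).
\]
Expand the product. A term is specified by a set
$E\subset\{1,\dots,k\}$ of $j$ factors in which $zP$ is chosen, by centers
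$c_1,\dots,c_j\in\mathcal W$, and by the total time $t$. Its entries have
modulus $|z|^jN^{-1/2}|X_f|$, where
\[
f=\sum_{\mathbf s}q(\mathbf s)\prod_{i=1}^j\chi_{c_i}(y_{s_i}).
\]
Here $q(\mathbf s)$ is the probability that a random walk with steps
uniform in $[T,2T)$ is at $s_1,\dots,s_j$ at the steps in $E$, and at $t$
at step $k+1$. Thus
\[
\sum q(\mathbf s)\le1,\qquad q(\mathbf s)\le T^{-j}.
\]
The quantity $X_f$ does not involve $\theta$ or $\mathcal W$. We will
bound it for all choices of centers in the whole grid.

By \eqref{paley} and \eqref{mgf},
$F(w)\le C^j\sum q(\mathbf s)\prod F_{c_i}(y_{s_i})$. Suppose $w$ belongs
to a family with $b(\w)=b$. There are at most $\ell b$ special indices,
and $F_{c_i}(y_s)\le(L\kappa)^{-3}\le1/t$ at every other index. Hence
$\sum_sF_{c_i}(y_s)\le2\ell b$. Using this in one factor of $F(w)^2$ gives
\[
F(w)^2\le\Bigl(\frac{C\ell b}T\Bigr)^j
\sum_{\mathbf s}q(\mathbf s)\prod_{i=1}^jF_{c_i}(y_{s_i}).
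\]
Multiply over the $m$ paths and apply Lemma~\ref{rare} to each choice of
marks. We get
\[
A_b^2\le\Bigl(\frac{C\ell b}T\Bigr)^{jm}
\bigl(N^4C^{j+1}L^{-2j}\bigr)^m\epsilon_b .
\]
For $b<b_0$ we have $\ell b\le\LL^{10}$. For $b\ge b_0$ we have
$(C\ell b)^{jm}\le\Xi(b)$, and $\Xi(b)^2\epsilon_b^{1/2}\le2^{-b}$ by
\eqref{xismall}. Proposition~\ref{moments} therefore gives
\[
\bigl(\E|X_f|^{2m}\bigr)^{1/2m}\le
N^2(L\sqrt T)^{-j}\exp\bigl(C(j+1)\LL^{1/10}\log\LL\bigr).
\]
The probability that $|X_f|$ exceeds this by a factor $e^{10(j+1)}$ is at
most $N^{-20(j+1)}$. For given $j$ there are at most $N^{2j+3}$ choices of
$L$, $E$, $t$, the centers and the endpoints. So with probability
$1-O(N^{-6})$, for all of these choices,
\[
|X_f|\le N^3(LT^{1/3})^{-j}.
\]
On this event, for all $\theta$, all $\mathcal W$ and $|z|\le1$,
\[
\|\mathcal M(z)\|\le
N^4\Bigl(1+\frac{|\mathcal W|}{LT^{1/3}}\Bigr)^k\le N^5\le\exp(5k\eta^2).
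\]
Since $L\le\sqrt N\LL^{-22}$, Lemma~\ref{antiwick} allows us to apply
Lemma~\ref{analytic} with $P_0=\Op^+(\sum_{\mathcal W}\chi_c)$. It gives
$\int\sum_{\mathcal W}\chi_c\,d\mu_\psi\ll\LL^{-3}$, which proves part
(2).

\subsection{Conclusion of the proof}
Let $V$ be random again, and let $\mathcal B_N$ be the set of
$V\in\mathcal V_B$ for which the conclusion fails at $N$. By
\eqref{sigma}, $\|\xi/N\|_\sigma\le N^{-1+o(1)}$ with probability at least
$1/2$. If $V+h\in\mathcal V_B$ and $\|h\|_\sigma\le1/\LL$, then
$V\in\mathcal V_{2B}$. So Lemma~\ref{shift} and the last two subsections
give $\Prob(V\in\mathcal B_N)\ll N^{-3}$. The Borel--Cantelli lemma,
applied for each integer $B$, proves the theorem. \qed

\section{Proof of Theorem~\ref{thm:value}}\label{sec:value}

We now fix a $V$ which satisfies Theorem~\ref{thm:deloc} and
Lemma~\ref{simple}, and use the randomness of $S$.

\subsection{Discarding heavy squares}
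Let $\psi$ be an eigenfunction of $U_V$ and put
$\Gamma=\exp(\frac14\LL^{1/5})$. For each $L$ in
Theorem~\ref{thm:deloc}(2), remove from $\TT$ the squares of
$\mu_\psi$-measure greater than $1/(L\Gamma)$. There are at most $L\Gamma$
of these. Let $G$ be the remaining set, and put
\[
\psi^G=\Op^+(1_G)\psi,\qquad\mu^G=\mu_\psi|_G .
\]
There are $O(\LL)$ values of $L$, so
\begin{equation}\label{bad}
\|\psi-\psi^G\|_2^2\le\mu_\psi(\TT\setminus G)\ll1/\LL .
\end{equation}
For an arc $I\subset\T$ define
\[
\mathcal E(I)=\iint_{(I\times\T)^2}
\frac{d\mu^G(y)\,d\mu^G(y')}{|y-y'|+N^{-1/2}} .
\]

\begin{lem}\label{energy}
If $|I|\ge\exp(-\LL^{1/10})$, then $\mathcal E(I)\ll\LL|I|^2$.
\end{lem}
\begin{proof}
Let $L_0=\exp(2\LL^{0.45})$. A rectangle with sides at least $1/L_0$ has
$\mu_\psi$-measure $\ll$ its area. This follows from
Theorem~\ref{thm:deloc}(1) on majorizing its indicator by a trigonometric
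polynomial. In particular $\mu^G(I\times\T)\ll|I|$.

We claim that for $1\le L\le\sqrt N$, a ball of radius $1/L$ meets
$I\times\T$ in a set of $\mu^G$-measure $O(|I|/L)$. For $L\le L_0$ this
follows from the bound for rectangles. For larger $L$, the definition of
$G$ bounds the measure by $O(\LL^{22}/(L\Gamma))$, and
$\LL^{22}/\Gamma\le|I|$. Summing over dyadic $L$ proves the lemma.
\end{proof}

\subsection{A fourth moment}
Let $I\subset\R$ be an interval of length at most $1/10$, and let $I^*$ be
its $N^{-1/2}$-neighborhood. Let $g$ be supported in $I$, with
$|g^{(i)}|\ll N^{i/2}$ for $i\le2$. Let $\Theta$ be real with $\Theta''$
bounded on $I^*$, and let $x_*\in\R$. Put
$\Theta_\gamma=\Theta+\gamma(x-x_*)^2$ and
$Z_\gamma=\FF^{-1}\bigl(e(N\Theta_\gamma)\,g\,\psi^G\bigr)$.

\begin{lem}\label{fourth}
We have $\int_{-1}^1\|Z_\gamma\|_4^4\,d\gamma\ll\mathcal E(I^*)$.
\end{lem}
\begin{proof}
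Let $\omega\ge1_{[-1,1]}$ be a Schwartz function with Fourier transform
supported in $[-1,1]$. Write $Z_\gamma=\sum_aZ_{\gamma,a}$, where
$Z_{\gamma,a}$ collects the coherent states in $\psi^G$ whose position
lies in $[a/\sqrt N,(a+1)/\sqrt N)$. When we expand
$\int\|Z_\gamma\|_4^4\,\omega(\gamma)d\gamma$, only points of $NI$ with
$Q_1+Q_2=Q_3+Q_4$ and
\[
|Q_1^2+Q_2^2-Q_3^2-Q_4^2|=2|Q_1-Q_3||Q_1-Q_4|\le N
\]
contribute. So $(a_1,a_2)$ agrees with $(a_3,a_4)$ or $(a_4,a_3)$ up to
$O(1)$. By Cauchy--Schwarz,
\begin{equation}\label{square}
\int\|Z_\gamma\|_4^4\,\omega\,d\gamma\ll
\int\frac1N\sum_Q\Bigl(\sum_a|Z_{\gamma,a}(Q)|^2\Bigr)^2\omega\,d\gamma .
\end{equation}

Put $\mathcal K(u)=\sqrt N/(1+N\|u\|^2)$, and for $y=(x,p)$ put
$\pi_\gamma(y)=p+\Theta_\gamma'(x)$. Summing by parts twice gives
\[
\bigl|\FF^{-1}(e(N\Theta_\gamma)g\phi_y)(Q)\bigr|\ll
(1+|\gamma|)^2N^{-1/4}\mathcal K(Q/N+\pi_\gamma(y)).
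\]
The left side vanishes unless $x\in I^*$. For each $a$, the sum of
$\mathcal K(Q/N+\pi_\gamma(y))/N$ over the corresponding $y$ is
$O(\sqrt N)$. Cauchy--Schwarz then gives
\[
\sum_a|Z_{\gamma,a}(Q)|^2\ll(1+|\gamma|)^4
\int_{I^*\times\T}\mathcal K(Q/N+\pi_\gamma(y))\,d\mu^G(y).
\]
Also $\frac1N\sum_Q\mathcal K(Q/N+u)\mathcal K(Q/N+u')\ll\mathcal K(u-u')$.
By \eqref{square}, it remains to show that
\[
\int\mathcal K\bigl(\pi_\gamma(y)-\pi_\gamma(y')\bigr)
(1+|\gamma|)^8\omega(\gamma)\,d\gamma\ll\frac1{|y-y'|+N^{-1/2}} .
\]
The argument of $\mathcal K$ is linear in $\gamma$ with slope $2(x-x')$.
So the integral of $\mathcal K$ over a unit interval is
$O(\min(\sqrt N,|x-x'|^{-1}))$. If $\|p-p'\|\ge C(1+|\gamma|)|x-x'|$, we
use instead $\mathcal K\ll\|p-p'\|^{-1}$. These bounds and the decay of
$\omega$ finish the proof.
\end{proof}

\subsection{A central limit theorem}
Fix complex numbers $c_{a,l}$ for $1\le a\le r$, $|l|\le d$. Put
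$c_a(x)=\sum_lc_{a,l}e(lx)$ and $\Sigma=\sum|c_{a,l}|^2$. For orthonormal
eigenfunctions $\psi_1,\dots,\psi_r$ of $U_V$ let $v=\sum_ac_a\psi_a$. By
\eqref{relation},
\[
\sum_{a,l}c_{a,l}\varphi_a(Q+l)=(\FF^{-1}D_\Theta v)(Q).
\]
The characteristic function that we must evaluate is therefore
\[
\mathcal C(S)=\frac1N\sum_Q\exp\bigl(i\Re(\FF^{-1}D_\Theta v)(Q)\bigr).
\]

Theorem~\ref{thm:deloc}(1), polarization and Lemma~\ref{antiwick} give
$\langle\Op(e_n)\psi_a,\psi_{a'}\rangle\ll e^{-\sqrt\LL}$ for
$0<|n|\le e^{\sqrt\LL}$. Expanding in Fourier series, we deduce that for
$g\in C^2(\T)$ and $|l|\le e^{\sqrt\LL}$,
\begin{multline}\label{que}
\frac1N\sum_Qg(Q/N)v(Q+l)\overline{v(Q)}\\
=1_{l=0}\int g\sum_a|c_a|^2+O\bigl(\|g\|_{C^2}e^{-\sqrt\LL}\bigr).
\end{multline}

Fix a small $\epsilon>0$. Divide $\T$ into $R_1$ equal \emph{long} arcs,
and subdivide these into a total of $R_2$ equal \emph{short} arcs, where
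\[
R_1=\lceil\LL^2\rceil,\qquad
R_2=R_1\lceil\exp((\log\LL)^3)\rceil .
\]
Put $\delta_1=\exp(-(\log\LL)^2)$ and $\delta_2=\exp(-(\log\LL)^4)$. Let
$\vartheta$ be a function of Gevrey class $3/2$, supported in $(0,1)$ and
equal to $1$ on $[\epsilon,1-\epsilon]$. For an arc $I$ with left endpoint
$x_I$, let $\vartheta_I$ be $\vartheta$ rescaled to $I$. Define
\[
h=\sum_{I\ \mathrm{long}}\gamma_I(x-x_I)^2\vartheta_I
+\sum_{I\ \mathrm{short}}\Bigl(\frac{\alpha_I}N+\beta_I(x-x_I)\Bigr)
\vartheta_I .
\]
The coefficients are independent: $\gamma_I$ is uniform in
$[0,\delta_1]$, $\alpha_I$ is uniform in $[0,1]$, and $\beta_I/\delta_2$
has a fixed smooth density supported in $[0,1]$.

For an arc of length $1/R$ and $i\le2$, the Fourier coefficients of
$(x-x_I)^i\vartheta_I$ are $O(\exp(-\sqrt{|n|/R}))$. By \eqref{sigma}, this
function has $\sigma$-norm at most $\exp(C(\log R)^{11/10})$. Hence
$\|h\|_\sigma\le1/\LL$ always.

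\begin{prop}\label{clt}
For large $N$, uniformly in the eigenfunctions and in $S$ with
$\|S\|_{C^3}\le B$,
\[
\Prob_h\bigl(|\mathcal C(S+h)-e^{-\Sigma/4}|>C\sqrt\epsilon\bigr)
\le8\exp(-\epsilon^2\LL^2),
\]
where $C$ does not depend on $\epsilon$.
\end{prop}
\begin{proof}
Fix a smooth function with values in $[0,1]$, supported in
$[\epsilon,1-\epsilon]$ and equal to $1$ on $[2\epsilon,1-2\epsilon]$. Let
$g_I$ be its rescaling to a short arc $I$. We use only those $I$ on which
$\vartheta_{I'}=1$, where $I'$ is the long arc containing $I$. By
\eqref{que}, $\|v-\sum g_Iv\|_2^2\ll\epsilon$. So, with an error
$O(\sqrt\epsilon)$ in $\mathcal C(S+h)$, we may replace
$\FF^{-1}D_{\Theta+h}v$ by $\sum_IY_I$, where
\[
\begin{gathered}
Y_I=\FF^{-1}\bigl(e(\alpha_I+N\beta_I(x-x_I))\,v_I\bigr),\\
v_I=e\bigl(N\Theta+N\gamma_{I'}(x-x_{I'})^2\bigr)g_Iv .
\end{gathered}
\]
Given the $\gamma_{I'}$, the variables $Y_I(Q)$ are independent, and their
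laws are invariant under rotation.

We first compute their variances. Regarding $v_I$ as a finitely supported
function on $\Z$, we have
\[
\E_{\alpha,\beta}|Y_I(Q)|^2=\sum_le(lQ/N)\,\E e(l\beta_I)\,
\frac1N\sum_{Q'}v_I(Q'+l)\overline{v_I(Q')} .
\]
The terms with $|l|>\delta_2^{-2}$ total $O(\delta_2)$, by the decay of
$\E e(l\beta_I)$. For the other $l$, the inner sum has the form
\eqref{que} with $\|g\|_{C^2}\ll\delta_2^{-4}$, because $\Theta$ is
bounded in $C^3$. Hence, for every $Q$,
\[
\E_{\alpha,\beta}|Y_I(Q)|^2=\int g_I^2\sum_a|c_a|^2+O(\delta_2).
\]
Each variance is $O(1/R_2)$, and their sum is $\Sigma+O(\epsilon)$.

Next we verify Lindeberg's condition on average. Let $Y_I^G$ be obtained
by replacing each $\psi_a$ by $\psi_a^G$. The $g_I$ have disjoint
supports, so \eqref{bad} gives $\sum_I\|Y_I-Y_I^G\|_2^2\ll1/\LL$. For
fixed $\alpha_I,\beta_I$, Lemmas~\ref{fourth} and~\ref{energy}, applied to
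each $\psi_a$, bound the mean of $\|Y_I^G\|_4^4$ over $\gamma_{I'}$ by
$O(\delta_1^{-1}\LL R_2^{-2})$. Since
$\min(|Y|^2,|Y|^4)\ll|Y-Y^G|^2+|Y^G|^4$, we obtain
\[
\frac1N\sum_Q\sum_I\E\min(|Y_I(Q)|^2,|Y_I(Q)|^4)
\ll\frac1\LL+\frac\LL{\delta_1R_2}=o(1).
\]
For a rotation invariant variable $Y$, Taylor's formula gives
\[
\bigl|\E e^{i\Re Y}-e^{-\E|Y|^2/4}\bigr|
\ll\E\min(|Y|^2,|Y|^4)+(\E|Y|^2)^2 .
\]
We apply this given the $\gamma_{I'}$, multiply over $I$, and average over
$Q$ and the $\gamma_{I'}$. The result is
\begin{equation}\label{mean}
\E_h\,\mathcal C(S+h)=e^{-\Sigma/4}+O(\sqrt\epsilon).
\end{equation}

Finally, sort the coefficients of $h$ into $R_1$ independent groups, one
for each long arc. By \eqref{que}, $|v|^2$ has mass $O(1/R_1)$ on each
long arc. So changing at most $\epsilon R_1$ groups changes
$\mathcal C(S+h)$ by $O(\sqrt\epsilon)$. In a product of $R$ probability
spaces, the points at Hamming distance at least $\epsilon R$ from a set of
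probability at least $1/2$ have probability at most $2e^{-\epsilon^2R}$
\cite[Proposition 2.1.1]{Ta}. Therefore the real and imaginary parts of
$\mathcal C(S+h)$ are within $O(\sqrt\epsilon)$ of their medians, except
with probability $8e^{-\epsilon^2R_1}$. As $|\mathcal C|\le1$, the medians
are within $O(\sqrt\epsilon)$ of the means, and \eqref{mean} finishes the
proof.
\end{proof}

\subsection{Conclusion of the proof}
For each $N$ fix an orthonormal eigenbasis of $U_V$. It does not depend on
$S$. By Lemma~\ref{shift} and Proposition~\ref{clt}, for each $r$-tuple
from this basis,
\[
\Prob\bigl(\|S\|_{C^3}\le B,\
|\mathcal C(S)-e^{-\Sigma/4}|>C\sqrt\epsilon\bigr)
\ll\exp(-\tfrac12\epsilon^2\LL^2).
\]
There are at most $N^r$ tuples, and
$\sum_NN^r\exp(-\frac12\epsilon^2\LL^2)<\infty$. We apply the
Borel--Cantelli lemma for all integers $r,d,B$, all rational $\epsilon$
and all Gaussian rational coefficients $c_{a,l}$. It follows that for
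almost every $S$, $\mathcal C(S)\to e^{-\Sigma/4}$ uniformly over the
tuples. Since $\mathcal C$ is Lipschitz in the $c_{a,l}$, uniformly in
$N$, the convergence holds uniformly for all bounded coefficients.

By Lemma~\ref{simple} and \eqref{relation}, any orthonormal
eigenfunctions of $U_N(\Phi)$ come from such a tuple, up to factors of
modulus one, and these factors can be absorbed in the coefficients. The
limit $e^{-\Sigma/4}$ is the joint characteristic function of independent
standard complex Gaussians. As $V$ and $S$ are independent,
Theorem~\ref{thm:value} follows from Fubini's theorem and L\'evy's
continuity theorem. \qed

\end{document}
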